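\documentclass[11pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Monotone symplectic manifolds do not fiber symplectically over the $2$--torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A projective manifold with ample canonical or anticanonical bundle has no
nowhere vanishing holomorphic $1$--form, and hence no smooth morphism onto an
elliptic curve. We prove that this is a theorem of symplectic topology. If the
class of a symplectic form on a closed manifold is a multiple, of either sign,
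of the first Chern class, then there is no submersion onto the $2$--torus with
symplectic fibers, and no transversely Euclidean symplectic foliation of
codimension two. Moreover, every symplectic isotopy has an invariant measure
with rotation vector zero. The results hold in every dimension and need no
assumption on Novikov homology or Gromov--Witten invariants. They follow from
an exponential lower bound for the displacement energy of balls in finite
covers. A $\mathbb{C}P^{1}$--bundle over the $4$--torus shows that the
hypothesis cannot be replaced by its ``nef and big'' version.

\begin{description}
\item[2020 Mathematics subject classification:] 57R17 (53D40, 14J45)

\item[Key words and phrases:] monotone symplectic manifolds, symplectic
fibrations, zeros of $1$--forms, spectral invariants, $\mathbb{C}P^{1}$--bundles
\end{description}
\end{abstract}

\section{Introduction}

Throughout, $(X,\omega )$ is a closed connected symplectic manifold of
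dimension $2n$. Covers of $X$ are connected and carry the lifts of $\omega $
and of a fixed compatible Riemannian metric. We call $X$ \emph{monotone} if
\begin{equation*}
[\omega ]=\lambda \,c_{1}(X)\in H^{2}(X;\mathbb{R})
\end{equation*}
for a real number $\lambda $ \emph{of either sign}. The cases $\lambda >0$ and
$\lambda <0$ are the symplectic counterparts of Fano manifolds and of manifolds
with ample canonical bundle.

The conifold transitions of Smith, Thomas and Yau \cite{STY} were designed to
test how much of the geometry of projective manifolds survives in the
symplectic category. Jiang \cite{J} showed that the canonical transitions of
$\mathbb{C}P^{1}$--bundles over projective surfaces cannot be told apart from
K\"{a}hler $3$--folds by their smooth topology. One therefore wants
properties of the symplectic form itself. In dimension four such properties
come from Seiberg--Witten theory. In higher dimensions they usually come from
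counting holomorphic curves, as in the use of Mori theory by Corti and Smith
\cite{CS}, and this requires knowing that some count is nonzero. Little is
known about an arbitrary monotone manifold. Its symplectic circle actions are
Hamiltonian (see \cite{LuO}). On the other hand, even for $\lambda >0$ it can
have infinite fundamental group, as the twistor spaces studied by Reznikov
\cite{R} and Fine and Panov \cite{FP} show.

In algebraic geometry, a basic consequence of positivity of the canonical
bundle is that maps to elliptic curves must have singular fibers. This line of
results includes the theorems of Migliorini \cite{Mi} and Kov\'{a}cs \cite{K}
on smooth families. Zhang \cite{Z} proved that every holomorphic $1$--form on
a projective manifold with ample canonical bundle has a zero, and Popa and
Schnell \cite{PS} extended this to all manifolds of general type. A Fano
manifold has no nonzero holomorphic $1$--form at all. The proofs rest on
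vanishing theorems, which are not available on a symplectic manifold. Our main
result is that the phenomenon persists nevertheless.

\begin{theorem}
\label{mt}Let $(X,\omega )$ be monotone.

\begin{enumerate}
\item[(i)] For any two closed $1$--forms $\alpha ,\beta $ on $X$, the form
$\alpha \wedge \beta \wedge \omega ^{n-1}$ vanishes at some point. In
particular, there is no submersion $X\rightarrow T^{2}$ with symplectic fibers.

\item[(ii)] More generally, $X$ has no transversely Euclidean foliation of
codimension two with symplectic leaves.
\end{enumerate}
\end{theorem}

Transversely Euclidean foliations are recalled in Definition \ref{def}. Zhang's
theorem extends as follows, with no integrability assumption.

\begin{corollary}
\label{mc}Let $(X,\omega )$ be monotone, let $J$ be an almost complex structure
tamed by $\omega $, and let $E$ be a flat Hermitian vector bundle of positive
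rank. If $\sigma $ is a closed $E$--valued $1$--form of type $(1,0)$, then
$\sigma _{x}:T_{x}X\rightarrow E_{x}$ fails to be surjective at some point $x$.
In particular, every closed $(1,0)$--form on $X$ has a zero.
\end{corollary}

Part (i) of Theorem \ref{mt} is the autonomous case of a statement about all
symplectic isotopies. Let $\{\varphi _{s}\}_{0\leq s\leq 1}$ be such an
isotopy, with $\varphi _{0}=id$ and $\varphi _{1}=\varphi $. The
\emph{rotation vector} of a $\varphi $--invariant probability measure $\nu $ is
the class in $H_{1}(X;\mathbb{R})$ whose value on a closed $1$--form $\beta $ is
\begin{equation*}
\int_{X}b_{\beta }\,d\nu ,\qquad \text{where }\ b_{\beta }(x)=\int_{0}^{1}\beta
\Big(\frac{d}{ds}\varphi _{s}(x)\Big)ds.
\end{equation*}
Let $X^{ab}$ be the cover of $X$ with deck group $H_{1}(X;\mathbb{Z})/\mathrm{torsion}$.

\begin{theorem}
\label{iso}Let $(X,\omega )$ be monotone. There is a constant $A$ with the
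following property. If $\widehat{\varphi }$ is the time--one map of the lift to
$X^{ab}$ of a symplectic isotopy of $X$, then
\begin{equation*}
\min_{x\in X^{ab}}d(x,\widehat{\varphi }^{N}(x))\leq A\log N\qquad
\text{for all sufficiently large }N.
\end{equation*}
Consequently, every symplectic isotopy of $X$ has an invariant probability
measure with rotation vector zero.
\end{theorem}

Both theorems come from the following estimate. Here $B(p,R)$ is the closed
metric ball. The displacement energy $e(B)$ of a compact set $B$ is the infimum
of $\int_{0}^{1}(\max F_{s}-\min F_{s})\,ds$ over the Hamiltonians $F$ whose
time--one map moves $B$ off itself. It is $\infty $ if there is no such $F$.

\begin{theorem}
\label{exp}Let $(X,\omega )$ be monotone. There are constants $a,R_{0}>0$ such
that, in every finite cover $X^{\prime }$ of $X$,
\begin{equation*}
e(B(p,R))\geq \exp (aR)\qquad \text{for all }p\in X^{\prime }\text{ and }R\geq R_{0}.
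\end{equation*}
\end{theorem}

Thus, as far as displacement energy is concerned, covers of a monotone manifold
are at least as large as the hyperbolic plane. This includes abelian covers,
whose volume growth is only polynomial.

\begin{remark}
{\rm The closest earlier symplectic results need a nonzero topological input.
L\^{e} and Ono \cite{LeO} obtain fixed points of a symplectic isotopy from the
Novikov homology of its flux, and Ionel and Parker \cite{IP} obtain holomorphic
tori in symplectic mapping tori from Lefschetz numbers. The first input
vanishes for the dual flow of a nowhere zero closed $1$--form. The second can
vanish when the fiber has Euler characteristic zero. Our proof uses neither.

Several of its ingredients have precedents. Comparing action with index on a
monotone manifold is a standard device, used for example by Entov and
Polterovich \cite{EP}. Bounded primitives on covers are used to control actions
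by Polterovich \cite{P} and by Cieliebak, Frauenfelder and Paternain
\cite{CFP}. Displacement energy on covers is used by Lalonde and Polterovich
\cite{LP}. We combine these ideas in a differential inequality for spectral
invariants whose constants do not depend on the cover.

Our results constrain the symplectic form and not the underlying smooth
manifold. In particular, they do not decide whether a monotone $6$--manifold
with $\lambda >0$ must be K\"{a}hler.}
\end{remark}

Section 2 translates the geometric hypotheses into a statement about Poisson
brackets and gives examples showing that the results are sharp. Theorem
\ref{exp} is proved in Section 3.2. The remaining results are deduced from it
in Section 3.3.

\section{Symplectic fibrations over $T^{2}$ and $\mathbb{C}P^{1}$--bundles}

For a function $F$ on a symplectic manifold, let $V_{F}$ be its Hamiltonian
vector field, and write $\{F,G\}=dG(V_{F})$. With a sign depending only on
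conventions,
\begin{equation}
\{F,G\}\,\omega ^{n}=\pm n\,dF\wedge dG\wedge \omega ^{n-1}.  \label{bracket}
\end{equation}
Hence $\{F,G\}\neq 0$ at a point exactly when $dF$ and $dG$ are independent
there and their common kernel is a symplectic subspace.

\begin{definition}
\label{def}A foliation of codimension two is \textsl{transversely Euclidean} if
it is defined by local submersions to $\mathbb{R}^{2}$ which, on overlaps,
locally differ by isometries of $\mathbb{R}^{2}$. A regular cover
$\widehat{X}\rightarrow X$ is \textsl{admissible} if its deck group is
residually finite.
\end{definition}

The fibers of a submersion to $T^{2}$ form a transversely Euclidean foliation.
So does the common kernel of two pointwise independent closed $1$--forms. The
cover $X^{ab}$ is admissible.

\begin{lemma}
\label{develop}Suppose that one of the following holds.

\begin{enumerate}
\item[(a)] $X$ has a transversely Euclidean foliation of codimension two with
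symplectic leaves.

\item[(b)] There are $J$, $E$ and $\sigma $ as in Corollary \ref{mc}, with
$\sigma $ surjective at every point.
\end{enumerate}

\noindent Then there are an admissible cover $\widehat{X}$ and smooth functions
$F,G$ on $\widehat{X}$ with bounded differentials such that $\inf \{F,G\}>0$.
\end{lemma}

\begin{proof}
In case (a), continuing one local submersion gives a submersion from the
universal cover to $\mathbb{R}^{2}$. It is equivariant under a homomorphism
$h:\pi _{1}(X)\rightarrow \mathrm{Isom}(\mathbb{R}^{2})$, so it descends to a
map $(F,G)$ on the cover $\widehat{X}$ corresponding to $\ker h$. The image of
$h$ is a finitely generated linear group, and is therefore residually finite by
Malcev's theorem \cite{Ma}. The functions $|dF|^{2}+|dG|^{2}$ and $|\{F,G\}|$
descend to the compact manifold $X$. The second has no zero, by
(\ref{bracket}). As $\widehat{X}$ is connected, $\{F,G\}$ has constant sign,
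and we replace $G$ by $-G$ if necessary.

In case (b), let $k$ be the rank of $E$. On the universal cover, a parallel
unitary frame of $E$ identifies $\sigma $ with $dD$ for a map $D$ to
$\mathbb{C}^{k}$. This map is equivariant under a homomorphism
$\pi _{1}(X)\rightarrow U(k)\ltimes \mathbb{C}^{k}$, so it again descends to an
admissible cover. Let $F+iG$ be its first component. Then $dF$ and $dG$ are
bounded. For each unit covector $\ell \in E_{x}^{\ast }$, the form
$\ell \circ \sigma _{x}$ is nonzero and complex linear. Its kernel is a complex
hyperplane, which is symplectic because $J$ is tame. Therefore
\begin{equation*}
\mathrm{Re}(\ell \circ \sigma _{x})\wedge \mathrm{Im}(\ell \circ \sigma _{x})
\wedge \omega ^{n-1}\neq 0.
\end{equation*}
The unit sphere bundle of $E^{\ast }$ is compact, so (\ref{bracket}) gives
$\inf |\{F,G\}|>0$. We fix the sign as before.
\end{proof}

The torus is the only base surface excluded by Theorem \ref{mt}, since the
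product of two copies of any other closed oriented surface is monotone. The
next example shows that the equality $[\omega ]=\lambda c_{1}$ is needed
exactly. It is not enough that $c_{1}^{n}>0$ and that $c_{1}$ be a limit of
classes of symplectic forms.

\begin{example}
\label{ExP}{\rm On $T^{4}=\mathbb{R}^{4}/\mathbb{Z}^{4}$ put
\begin{equation*}
\tau _{1}=dx_{1}\wedge dx_{2}+dx_{3}\wedge dx_{4},\qquad
\tau _{2}=dx_{1}\wedge dx_{3}-dx_{2}\wedge dx_{4}.
\end{equation*}
Then $\tau _{1}^{2}=\tau _{2}^{2}=2\,vol$ and $\tau _{1}\wedge \tau _{2}=0$. Let
$Y\rightarrow T^{4}$ be a principal $\mathbb{R}/\mathbb{Z}$--bundle with a
connection form $\theta $ satisfying $d\theta =\tau _{1}$. Collapsing the
circles in the two boundary components of $Y\times [-1,1]$ gives the
$\mathbb{C}P^{1}$--bundle $X=\mathbb{P}(L\oplus \mathbb{C})$, where $L$ is the
line bundle associated with $Y$. With $t$ the coordinate on $[-1,1]$, the
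closed forms
\begin{equation*}
\omega _{\varepsilon }=d(t\theta )+\varepsilon \tau _{2}
\end{equation*}
are smooth on $X$, and $\Omega =dt\wedge \theta \wedge vol$ is a volume form.
We compute
\begin{equation*}
\omega _{\varepsilon }^{3}=6(t^{2}+\varepsilon ^{2})\,\Omega ,\qquad
dx_{1}\wedge dx_{3}\wedge \omega _{\varepsilon }^{2}=2\varepsilon \,\Omega .
\end{equation*}
So for every $\varepsilon >0$ the form $\omega _{\varepsilon }$ is symplectic,
and $(x_{1},x_{3}):X\rightarrow T^{2}$ is a submersion with symplectic fibers.

Letting $\varepsilon \rightarrow \infty $ shows that the horizontal bundle is
symplectically trivial. Hence $c_{1}(X)$ is the Euler class of the vertical
bundle. Both this class and $[\omega _{0}]$ have degree $2$ on a fiber
$\mathbb{C}P^{1}$, and each has opposite restrictions to the two sections
$t=\pm 1$. They are therefore equal. Thus
\begin{equation*}
\lim_{\varepsilon \rightarrow 0}[\omega _{\varepsilon }]=c_{1}(X),\qquad
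\left\langle c_{1}(X)^{3},[X]\right\rangle =\int_{-1}^{1}6t^{2}dt=4.
\end{equation*}}
\end{example}

The exponential rate in Theorem \ref{exp} is also optimal. In a finite cover of
a closed hyperbolic surface with sufficiently large injectivity radius,
$B(p,R)$ is a disc whose displacement energy is its area $2\pi (\cosh R-1)$.

\section{Displacement energy in covers of monotone manifolds}

From now on $X$ is monotone. In Section 3.1 we list the properties of spectral
invariants that we use, and bound the symplectic area of the orbits which carry
them. In Section 3.2 we turn this bound into a differential inequality and
prove Theorem \ref{exp}. Section 3.3 contains the applications.

Let $J_{0}$ be the compatible almost complex structure defining the metric on
$X$. Fix a connection $\nabla $ on $TX$ preserving $J_{0}$ and the metric, and
lift it to all covers. For a function $H$ on a finite cover $X^{\prime }$, and
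for a Hamiltonian $G:\mathbb{R}/\mathbb{Z}\times X^{\prime }\rightarrow \mathbb{R}$, put
\begin{equation*}
[H]=\max \left( |dH|+|\nabla dH|\right) ,\qquad [G]=\int_{0}^{1}[G_{s}]\,ds.
\end{equation*}
These seminorms do not involve the values of the functions. \emph{The constants
$C,C_{1},C_{2},C_{3},\delta _{0}$ below depend only on $(X,\omega ,J_{0},\nabla )$,
and not on the cover.}

\subsection{Spectral invariants and the area of their carriers}

Let $(M,\omega )$ be a closed symplectic $2n$--manifold and $G$ a Hamiltonian
on $M$. A \emph{capped orbit} is a contractible $1$--periodic orbit $x$ of $G$
together with a disc $u$ bounded by $x$, taken up to homotopy. Its action is
\begin{equation*}
\mathcal{A}_{G}(x,u)=\int_{0}^{1}G_{s}(x(s))\,ds-\int u^{\ast }\omega .
\end{equation*}
The sign of $V_{G}$ is chosen so that capped orbits are the critical points of
this functional. A nondegenerate capped orbit has a Conley--Zehnder index
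$\mu (x,u)$. We use the normalization in which the extrema of a $C^{2}$--small
Morse function, with constant cappings, have index $\pm n$.

Let $c(G)$ be the spectral invariant of the fundamental class, constructed for
all closed symplectic manifolds by Oh \cite{Oh}. It has the following
properties.

\begin{quote}
(S1) $|c(G)-c(G^{\prime })|\leq \max |G-G^{\prime }|$.

(S2) If all contractible $1$--periodic orbits of $G$ are nondegenerate, then
$c(G)=\mathcal{A}_{G}(x,u)$ for a capped orbit with $|\mu (x,u)|=n$.

(S3) If $H$ is autonomous and has no nonconstant contractible periodic orbit of
period at most $1$, then $c(H)=\max H$.

(S4) If $H\geq 0$ is autonomous, then $c(H)\leq e(\mathrm{supp}\,H)$.
\end{quote}

\noindent Property (S1) is proved in \cite{Oh}, and (S2) in \cite{U1}.
Properties (S3) and (S4) are the two halves of Usher's proof of the sharp
energy--capacity inequality \cite{U2}, where the sign of the Hamiltonian is
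opposite to ours. For our covers, the underlying Floer theory needs virtual
techniques \cite{FO} only when $\lambda <0$ and $2n\geq 8$. We use nothing
about it beyond (S1)--(S4).

Monotonicity enters only through the next lemma.

\begin{lemma}
\label{area}There is $C_{1}>0$ with the following property. Let $G$ be a
Hamiltonian on a finite cover of $X$, and let $(x,u)$ be a nondegenerate capped
orbit of $G$ with $|\mu (x,u)|\leq n$. Then
\begin{equation*}
\left\vert \int u^{\ast }\omega \right\vert \leq C_{1}(1+[G]).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\rho $ be the first Chern form of $\nabla $. By monotonicity,
$\omega =\lambda \rho +d\eta $ for a $1$--form $\eta $ on $X$. The length of
$x$ is at most $[G]$, so Stokes' theorem gives
\begin{equation}
\left\vert \int u^{\ast }\omega -\lambda \int u^{\ast }\rho \right\vert
\leq \max |\eta |\cdot [G].  \label{stokes}
\end{equation}
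It remains to bound $\int u^{\ast }\rho $.

Write a symplectic linear map of $\mathbb{C}^{n}$ as $\Phi =P+Q$, with $P$
complex linear and $Q$ antilinear. The identity
$\omega (\Phi v,\Phi iv)=|v|^{2}$ reads $|Pv|^{2}-|Qv|^{2}=|v|^{2}$. Hence $P$
is invertible and $\Vert QP^{-1}\Vert <1$. For a path $\Phi (s)$,
$0\leq s\leq 1$, starting at the identity, let $r(\Phi )$ be the total change
of $\arg \det_{\mathbb{C}}P(s)$. The function $r$ is the Maslov quasimorphism
on the universal cover of $Sp(2n,\mathbb{R})$ \cite{BG}. Up to sign, the
homogenization of $r/\pi $ is the mean index, which differs from the
Conley--Zehnder index by at most $n$ \cite{SZ}. So there is a constant $b_{n}$,
depending only on $n$, such that every nondegenerate path satisfies
\begin{equation}
|r(\Phi )|\leq \pi |\mu (\Phi )|+b_{n}.  \label{maslov}
\end{equation}

We express the linearized flow along $x$ in two unitary frames which agree at
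$s=0$. Let $\Phi (s)$ be its matrix in a frame that extends over $u$, so that
$\mu (\Phi )=\mu (x,u)$. Let $\Psi (s)$ be its matrix in the
$\nabla $--parallel frame. Then $\Phi =U\Psi $, where $U(s)\in U(n)$ is
parallel transport written in the first frame. Since $U$ is complex linear,
$r(\Phi )=r(U)+r(\Psi )$. Stokes' theorem for the induced connection on the
determinant line bundle gives $r(U)=\pm 2\pi \int u^{\ast }\rho $. Thus
\begin{equation}
2\pi \left\vert \int u^{\ast }\rho \right\vert \leq |r(\Phi )|+|r(\Psi )|.
\label{frames}
\end{equation}

A solution $\xi $ of the linearized equation satisfies
$\nabla _{s}\xi =\nabla _{\xi }V_{G_{s}}+\mathrm{Tor}(V_{G_{s}},\xi )$, where
$\mathrm{Tor}$ is the torsion of $\nabla $. Therefore $\Psi ^{\prime }=S\Psi $
with $\Vert S(s)\Vert \leq C[G_{s}]$. Let $S=S_{1}+S_{2}$ and $\Psi =P+Q$ be
the decompositions into linear and antilinear parts. Then
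$P^{\prime }=S_{1}P+S_{2}Q$, so
\begin{equation*}
\left\vert \frac{d}{ds}\log \det\nolimits_{\mathbb{C}}P\right\vert
=\left\vert \mathrm{tr}_{\mathbb{C}}(S_{1}+S_{2}QP^{-1})\right\vert
\leq 2n\Vert S\Vert .
\end{equation*}
This gives $|r(\Psi )|\leq 2nC[G]$. Together with (\ref{stokes}),
(\ref{maslov}) and (\ref{frames}), it proves the lemma.
\end{proof}

\begin{remark}
{\rm Since the disc $u$ lifts to the universal cover, it is enough for the form
$\eta $ to be defined and bounded there. So all the results of Section 1 remain
true if, for some $\lambda \in \mathbb{R}$, the lift of $\omega -\lambda \rho $
to the universal cover has a bounded primitive.}
\end{remark}

\subsection{Displacement energy of large balls}

We first need slowly varying functions supported in a large ball.

\begin{lemma}
\label{bump}There are $C_{2},\delta _{0}>0$ such that the following hold on
every finite cover $X^{\prime }$.

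\begin{enumerate}
\item[(i)] For $p\in X^{\prime }$ and $R\geq 4$ there is a smooth function
$H:X^{\prime }\rightarrow [0,1]$ with $H(p)=1$,
$\mathrm{supp}\,H\subset B(p,R)$ and $[H]\leq C_{2}/R$.

\item[(ii)] If $H$ is autonomous and $[H]\leq \delta _{0}$, then $c(H)=\max H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cover $X$ by finitely many geodesically convex balls of diameter less than
$1$, and choose a subordinate partition of unity. Lift each member to every
sheet over its ball. This gives a partition of unity $\{\chi _{j}\}$ on
$X^{\prime }$ whose supports have diameter less than $1$. Its multiplicity and
its $C^{2}$--norms are bounded independently of $X^{\prime }$. Pick
$p_{j}\in \mathrm{supp}\,\chi _{j}$. Let $h:X^{\prime }\rightarrow [0,1]$ be a
$(4/R)$--Lipschitz function equal to $1$ on $B(p,R/4)$ and to $0$ outside
$B(p,R/2)$, and put
\begin{equation*}
H=\sum_{j}h(p_{j})\chi _{j}.
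\end{equation*}
Then $H(p)=1$ and $\mathrm{supp}\,H\subset B(p,R/2+1)$. For a fixed point $y$
we can write $H=h(y)+\sum_{j}(h(p_{j})-h(y))\chi _{j}$. The terms whose
support contains $y$ have coefficients of size at most $4/R$. Differentiating
at $y$ gives the bound on $[H]$.

(ii) Fix a finite atlas of $X$ with uniformly bounded coordinate derivatives,
and lift it to $X^{\prime }$. A periodic orbit $x$ of period at most $1$ has
length at most $\delta _{0}$. If $\delta _{0}$ is small, it lies in one chart.
In that chart $\dot{x}$ has mean zero and
$|\ddot{x}|\leq C\delta _{0}|\dot{x}|$. Hence
$\max |\dot{x}|\leq \max |\ddot{x}|\leq C\delta _{0}\max |\dot{x}|$. For
$C\delta _{0}<1$ the orbit is constant, and (S3) applies.
\end{proof}

By part (ii), $c(tH)=t\max H$ until $t$ is of order $1/[H]$. The main point is
that $c(tH)$ stays comparable to $t\max H$ for an exponentially longer time.

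\begin{lemma}
\label{ml}Put $C_{3}=1+2C_{1}$. Let $H$ be a smooth function on a finite cover
of $X$ with $[H]\leq \delta $. Then for $0<t_{0}<t_{1}$,
\begin{equation}
\frac{c(t_{1}H)}{t_{1}}\geq \frac{c(t_{0}H)}{t_{0}}-\frac{C_{3}}{t_{0}}
-C_{1}\delta \log \frac{t_{1}}{t_{0}}.  \label{main}
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<\varepsilon <1$. We first choose a Hamiltonian $K$ with
$\max |K|\leq \varepsilon $ and $[K]\leq 1$ such that
\begin{equation*}
G^{t}=tH+K
\end{equation*}
is nondegenerate for almost every $t\in [t_{0},t_{1}]$. Varying $K$ moves the
endpoint of a given trajectory in any prescribed direction. By compactness
there is therefore a finite--dimensional space of Hamiltonians $K$ such that,
for $K$ near zero, the map
\begin{equation*}
(K,t,y)\longmapsto (y,\varphi _{tH+K}^{1}(y))
\end{equation*}
is transverse to the diagonal. By Sard's theorem, $tH+K$ is nondegenerate for
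almost every such pair $(K,t)$. Fubini's theorem now provides $K$.

Put $f(t)=c(G^{t})$. By (S1) this function is Lipschitz. We claim that for
almost every $t$ there is a capped orbit $(x,u)$ of $G^{t}$ with
\begin{equation}
|\mu (x,u)|=n,\qquad f(t)=\mathcal{A}_{G^{t}}(x,u),\qquad
f^{\prime }(t)=\int_{0}^{1}H(x(s))\,ds.  \label{carrier}
\end{equation}
The nondegenerate parameters form an open set of full measure. Cover it by
countably many intervals $I$ on each of which the finitely many orbits depend
smoothly on $t$. On such an interval, the capped orbits with $|\mu |=n$ form
countably many smooth families $(x_{j}^{t},u_{j}^{t})$. Let $a_{j}(t)$ be
their actions. Since capped orbits are critical points of the action,
\begin{equation*}
a_{j}^{\prime }(t)=\int_{0}^{1}H(x_{j}^{t}(s))\,ds.
\end{equation*}
By (S2), the sets $E_{j}=\{t\in I\mid f(t)=a_{j}(t)\}$ cover $I$. If $f$ is
differentiable at a non--isolated point $t$ of $E_{j}$, then
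$f^{\prime }(t)=a_{j}^{\prime }(t)$. Each $E_{j}$ has only countably many
isolated points, and $f$ is differentiable almost everywhere. This proves the
claim.

We have $[G^{t}]\leq t\delta +1$. For almost every $t$, (\ref{carrier}) and
Lemma \ref{area} therefore give
\begin{equation*}
f(t)-tf^{\prime }(t)=\int_{0}^{1}K_{s}(x(s))\,ds-\int u^{\ast }\omega
\leq 1+C_{1}(2+t\delta )=C_{3}+C_{1}\delta t.
\end{equation*}
Equivalently,
\begin{equation*}
\left( \frac{f(t)}{t}\right) ^{\prime }\geq -\frac{C_{3}}{t^{2}}-\frac{C_{1}\delta }{t}.
\end{equation*}
The function $f(t)/t$ is Lipschitz on $[t_{0},t_{1}]$, so we may integrate this
inequality. This gives (\ref{main}) with $f(t_{i})$ in place of $c(t_{i}H)$.
Finally $|f(t)-c(tH)|\leq \varepsilon $ by (S1), and we let
$\varepsilon \rightarrow 0$.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{exp}]
Put
\begin{equation*}
t_{0}=4C_{3},\qquad R_{0}=\max \{4,\,t_{0}C_{2}/\delta _{0}\},\qquad
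a=\frac{1}{4C_{1}C_{2}}.
\end{equation*}
Given $p\in X^{\prime }$ and $R\geq R_{0}$, take $H$ from Lemma \ref{bump}(i)
and let $\delta =C_{2}/R$. Then $[t_{0}H]\leq \delta _{0}$, so
$c(t_{0}H)=t_{0}$ by Lemma \ref{bump}(ii). Apply Lemma \ref{ml} with
$t_{1}=t_{0}\exp (aR)$. It gives
\begin{equation*}
\frac{c(t_{1}H)}{t_{1}}\geq 1-\frac{1}{4}-\frac{1}{4}=\frac{1}{2}.
\end{equation*}
The function $t_{1}H$ is nonnegative and supported in $B(p,R)$. By (S4),
\begin{equation*}
e(B(p,R))\geq c(t_{1}H)\geq t_{1}/2\geq \exp (aR).
\end{equation*}
This is the required bound.
\end{proof}

\subsection{Symplectic isotopies and fibrations}

A Hamiltonian with bounded differential spends only quadratic energy in moving
a ball for a given time. Comparing this with Theorem \ref{exp} shows that it
cannot move every point far.

\begin{lemma}
\label{return}Put $A=6/a$. Let $\widehat{X}$ be an admissible cover of $X$. Let
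$F_{s}$, $s\geq 0$, be a smooth time--dependent Hamiltonian on $\widehat{X}$
with $|dF_{s}|\leq v$ for a constant $v$, and let $\psi _{s}$ be its flow. Then
for every sufficiently large $N$ there is $x\in \widehat{X}$ with
\begin{equation*}
d(x,\psi _{N}(x))\leq A\log N.
\end{equation*}
\end{lemma}

\begin{proof}
Trajectories have speed at most $v$ and $\widehat{X}$ is complete, so the flow
exists for all time. Fix $p\in \widehat{X}$. After subtracting a function of
$s$, we may assume $F_{s}(p)=0$. Then $|F_{s}(y)|\leq v\,d(p,y)$.

Let $R=(3/a)\log N$, with $N$ so large that $R\geq R_{0}$. Suppose that
$d(x,\psi _{N}(x))>2R$ for all $x$. Then $\psi _{N}$ moves $B(p,R)$ off itself.
Up to time $N$, the trajectories starting in this ball stay in $B(p,R+vN)$. Put
$L=R+vN+2$. Choose a smooth function $\chi :\widehat{X}\rightarrow [0,1]$ which
equals $1$ on $B(p,L-1)$ and is supported in the interior of $B(p,L)$. The
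time--$N$ map of $\chi F_{s}$ agrees with $\psi _{N}$ on $B(p,R)$, and
\begin{equation*}
\int_{0}^{N}\left( \max \chi F_{s}-\min \chi F_{s}\right) ds\leq 2vNL.
\end{equation*}

Only finitely many nontrivial deck transformations $\gamma $ satisfy
$\gamma B(p,L)\cap B(p,L)\neq \emptyset $. By residual finiteness, some
subgroup $\Gamma ^{\prime }$ of finite index contains none of them. So $B(p,L)$
embeds in the finite cover $X^{\prime }=\widehat{X}/\Gamma ^{\prime }$, and
$\chi F_{s}$ defines a Hamiltonian on $X^{\prime }$. By path lifting, the image
of $B(p,R)$ is the whole ball of radius $R$ about the image of $p$. This ball
is displaced with energy at most $2vNL$. Theorem \ref{exp} gives
\begin{equation*}
N^{3}=\exp (aR)\leq 2vN\left( \frac{3}{a}\log N+vN+2\right) ,
\end{equation*}
which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{iso}]
Reparametrize the isotopy so that it is stationary near $s=0$ and $s=1$, and
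extend it by $\varphi _{s+1}=\varphi _{s}\circ \varphi $. It is generated by a
periodic family of closed $1$--forms on $X$. Their lifts to $X^{ab}$ are exact
and uniformly bounded. By Lemma \ref{return}, for every large integer $N$ there
is $\widehat{x}_{N}\in X^{ab}$ with
$d(\widehat{x}_{N},\widehat{\varphi }^{N}(\widehat{x}_{N}))\leq A\log N$. This
is the first assertion.

Let $x_{N}\in X$ be the image of $\widehat{x}_{N}$. Let $\nu _{N}$ be the
average of the point masses at $\varphi ^{k}(x_{N})$, $0\leq k<N$. A
subsequence of the $\nu _{N}$ converges weakly to a $\varphi $--invariant
probability measure $\nu $. Let $\beta $ be a closed $1$--form, with primitive
$G$ on $X^{ab}$. Then
\begin{equation*}
\left\vert \int b_{\beta }\,d\nu _{N}\right\vert
=\frac{\left\vert G(\widehat{\varphi }^{N}(\widehat{x}_{N}))-G(\widehat{x}_{N})\right\vert }{N}
\leq \max |\beta |\cdot \frac{A\log N}{N}.
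\end{equation*}
Hence $\int b_{\beta }\,d\nu =0$ for every $\beta $, so $\nu $ has rotation
vector zero.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{mt}]
We first show that on an admissible cover there are no functions $F,G$ with
bounded differentials and $m=\inf \{F,G\}>0$. Suppose there were, and let
$\psi _{s}$ be the flow of $F$. Then $G(\psi _{N}(x))-G(x)\geq mN$ for every
$x$. Hence
\begin{equation*}
d(x,\psi _{N}(x))\geq \frac{mN}{\sup |dG|}\qquad \text{for all }x\text{ and }N,
\end{equation*}
which contradicts Lemma \ref{return}.

Part (ii) now follows from Lemma \ref{develop}(a). For (i), suppose that
$\alpha \wedge \beta \wedge \omega ^{n-1}$ has no zero. Then local primitives
of $\alpha $ and $\beta $ define a transversely Euclidean foliation, and its
leaves are symplectic by (\ref{bracket}). This contradicts (ii). Finally, given
a submersion $X\rightarrow T^{2}$ with symplectic fibers, the pullbacks of the
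two coordinate $1$--forms would be such a pair $\alpha ,\beta $.
\end{proof}

\begin{proof}[Proof of Corollary \protect\ref{mc}]
If $\sigma $ were surjective everywhere, Lemma \ref{develop}(b) would produce a
pair $F,G$ of the kind excluded in the proof of Theorem \ref{mt}. The last
statement is the case of the trivial line bundle.
\end{proof}

To recover Zhang's theorem, take for $\omega $ a K\"{a}hler form in the
canonical class and recall that holomorphic $1$--forms on a compact K\"{a}hler
manifold are closed.

\begin{thebibliography}{99}
\bibitem{BG} J. Barge and \'{E}. Ghys, Cocycles d'Euler et de Maslov, Math.
Ann. 294 (1992), 235--265.

\bibitem{CFP} K. Cieliebak, U. Frauenfelder and G. P. Paternain, Symplectic
topology of Ma\~{n}\'{e}'s critical values, Geom. Topol. 14 (2010), 1765--1870.

\bibitem{CS} A. Corti and I. Smith, Conifold transitions and Mori theory,
Math. Res. Lett. 12 (2005), 767--778.

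\bibitem{EP} M. Entov and L. Polterovich, Rigid subsets of symplectic
manifolds, Compos. Math. 145 (2009), 773--826.

\bibitem{FP} J. Fine and D. Panov, Hyperbolic geometry and non--K\"{a}hler
manifolds with trivial canonical bundle, Geom. Topol. 14 (2010), 1723--1763.

\bibitem{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten
invariant, Topology 38 (1999), 933--1048.

\bibitem{IP} E.-N. Ionel and T. H. Parker, Gromov invariants and symplectic
maps, Math. Ann. 314 (1999), 127--158.

\bibitem{J} Y. Jiang, Topology of certain symplectic conifold transitions of
$\mathbb{C}P^{1}$--bundles, arXiv preprint, 2015.

\bibitem{K} S. J. Kov\'{a}cs, Smooth families over rational and elliptic
curves, J. Algebraic Geom. 5 (1996), 369--385.

\bibitem{LP} F. Lalonde and L. Polterovich, Symplectic diffeomorphisms as
isometries of Hofer's norm, Topology 36 (1997), 711--727.

\bibitem{LeO} H. V. L\^{e} and K. Ono, Symplectic fixed points, the Calabi
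invariant and Novikov homology, Topology 34 (1995), 155--176.

\bibitem{LuO} G. Lupton and J. Oprea, Cohomologically symplectic spaces: toral
actions and the Gottlieb group, Trans. Amer. Math. Soc. 347 (1995), 261--288.

\bibitem{Ma} A. I. Malcev, On isomorphic matrix representations of infinite
groups, Mat. Sb. 8 (1940), 405--422.

\bibitem{Mi} L. Migliorini, A smooth family of minimal surfaces of general
type over a curve of genus at most one is trivial, J. Algebraic Geom. 4
(1995), 353--361.

\bibitem{Oh} Y.-G. Oh, Construction of spectral invariants of Hamiltonian
paths on closed symplectic manifolds, in The breadth of symplectic and Poisson
geometry, 525--570, Progr. Math., 232, Birkh\"{a}user, Boston, 2005.

\bibitem{P} L. Polterovich, Growth of maps, distortion in groups and
symplectic geometry, Invent. Math. 150 (2002), 655--686.

\bibitem{PS} M. Popa and C. Schnell, Kodaira dimension and zeros of
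holomorphic one--forms, Ann. of Math. (2) 179 (2014), 1109--1120.

\bibitem{R} A. G. Reznikov, Symplectic twistor spaces, Ann. Global Anal. Geom.
11 (1993), 109--118.

\bibitem{SZ} D. Salamon and E. Zehnder, Morse theory for periodic solutions of
Hamiltonian systems and the Maslov index, Comm. Pure Appl. Math. 45 (1992),
1303--1360.

\bibitem{STY} I. Smith, R. P. Thomas and S.-T. Yau, Symplectic conifold
transitions, J. Differential Geom. 62 (2002), 209--242.

\bibitem{U1} M. Usher, Spectral numbers in Floer theories, Compos. Math. 144
(2008), 1581--1592.

\bibitem{U2} M. Usher, The sharp energy--capacity inequality, Commun. Contemp.
Math. 12 (2010), 457--473.

\bibitem{Z} Q. Zhang, Global holomorphic one--forms on projective manifolds
with ample canonical bundles, J. Algebraic Geom. 6 (1997), 777--787.
\end{thebibliography}

\end{document}
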